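# Crystal bases for all finite-dimensional representations of $U_q(\mathfrak{gl}(m|n))$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benkart, Kang and Kashiwara constructed crystal bases for the polynomial representations of $U_q(\mathfrak{gl}(m|n))$. We extend their odd Kashiwara operators to all finite-dimensional modules with integral weights, and prove that every such module has a crystal base. For each irreducible module, of any atypicality, we describe the crystal explicitly by pairs of tableaux subject to a planar condition. This also gives a character formula with only positive terms.

## 1. Introduction

Benkart, Kang and Kashiwara [BKK, Theorem 5.1] proved that each irreducible $U_q(\mathfrak{gl}(m|n))$-module in their category $\mathcal O_{\rm int}$ has a crystal base, given by hook tableaux. These modules are the polynomial representations, up to one-dimensional twists.

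Kwon [Kw] constructed crystal bases of Kac modules, using an odd operator modelled on the one for the negative half of the algebra. This covers the typical irreducible modules. He noted that existence for an arbitrary finite-dimensional irreducible module was unknown. Later work treats the negative half and its relation to Kac modules ([Cl] for $n=1$, [JKU] in general). As far as I know, these are the strongest previous results, and the general atypical case has remained open.

The characters of the irreducible modules are known [Se, Br], but the general formulas known to me, such as [SZ, Sg], are signed sums.

This paper contains three new results.

1. Every finite-dimensional module with integral weights has a crystal base. The axioms are those of [BKK]. The operators commute with module homomorphisms and agree with those of [BKK] on $\mathcal O_{\rm int}$.
2. Every irreducible module has a crystal with an explicit combinatorial description.
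3. Every irreducible character is given by a finite sum with positive terms.

The proof first constructs crystal bases for a generic one-parameter deformation of the Kac modules. A lattice path argument then shows that different composition factors of a Kac module have disjoint Gelfand–Tsetlin spectra. Finally, a maximum principle for traces allows us to specialize the parameter.

Gelfand–Tsetlin patterns for generic modules appear in [PSV]. The device of superposing two path families and recolouring strands comes from the theory of Temperley–Lieb immanants [RS]. That theory was related to ordinary type A crystals in [NP].

## 2. Definitions and main theorem

### 2.1. Modules

Fix $m,n\ge1$. Let $U=U_q(\mathfrak{gl}(m|n))$ over $\mathbb Q(q)$, with generators $e_i,f_i$ $(1\le i<m+n)$ and Cartan generators $d_a^{\pm1}$ $(1\le a\le m+n)$. We follow [BKK], but rename the letters $1,\dots,m+n$, so the odd simple root has index $m$.

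A *module* is finite-dimensional and graded by weights $\mu\in\mathbb Z^{m+n}$. On weight $\mu$, the element $d_a$ acts by $q^{\mu_a}$ and the parity operator $\sigma$ acts by $(-1)^{\mu_{m+1}+\dots+\mu_{m+n}}$.

Put $t=d_md_{m+1}$ and $h(\mu)=\mu_m+\mu_{m+1}$. Then $t$ commutes with $e_m$ and $f_m$, and
$$e_m^2=f_m^2=0,\qquad e_mf_m+f_me_m=\frac{t-t^{-1}}{q-q^{-1}},$$
$$\Delta e_m=e_m\otimes t^{-1}+\sigma\otimes e_m,\qquad \Delta f_m=f_m\otimes1+\sigma t\otimes f_m .$$

Put $\omega=(1^m|0^n)$ and $\delta=(1^m|(-1)^n)$. Shifting all weights of a module by a multiple of $\delta$ gives a module with the same operators $e_i,f_i$.

A weight is *dominant* if its first $m$ entries and its remaining entries are each weakly decreasing. The irreducible modules are the highest weight modules $V(\lambda)$ with $\lambda$ dominant.

### 2.2. Crystal bases

For $i\ne m$ we use the operators of [BKK]. Let $u$ be a weight vector with $e_iu=0$ that generates an $i$-string of dimension $l+1$. Put $u_s=f_i^{(s)}u$ if $i<m$, and $u_s=q^{s(l-s)}f_i^{(s)}u$ if $i>m$. Then $\tilde f_iu_s=u_{s+1}$ and $\tilde e_iu_s=u_{s-1}$, where $u_{-1}=u_{l+1}=0$.

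Let val be the order of vanishing at $q=0$. On a weight space where $t$ acts by the scalar $\zeta$, define
$$
(\tilde e_m,\tilde f_m)=\begin{cases}(q^{-1}\zeta e_m,\ f_m)&\text{if }\operatorname{val}\zeta>0,\\ (-q^{-1}e_m,\ \zeta^{-1}f_m)&\text{if }\operatorname{val}\zeta<0,\\ (e_m,\ qf_m)&\text{if }\zeta=1.\end{cases}\tag{1}
$$
In the first two cases,
$$\tilde e_m\tilde f_m+\tilde f_m\tilde e_m=\frac{1-\zeta^{\pm2}}{1-q^2},\tag{2}$$
where the sign is that of $\operatorname{val}\zeta$. This scalar has residue $1$.

Let $A\subset\mathbb Q(q)$ be the local ring at $q=0$. As in [BKK], a *crystal lattice* is a weight-graded $A$-lattice $L$ stable under all $\tilde e_i,\tilde f_i$. A *crystal base* is such an $L$ together with a set $B\subset \bar L=L/qL$ such that:

- $B=B^\bullet\cup -B^\bullet$ for a basis $B^\bullet$ of weight vectors;
- $\tilde e_i$ and $\tilde f_i$ map $B$ into $B\cup\{0\}$;
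- for $b,b'\in B$, we have $\tilde f_ib=b'$ if and only if $\tilde e_ib'=b$.

Its *crystal* is the coloured graph on $B/\pm1$.

For modules in $\mathcal O_{\rm int}$ we have $h\ge0$, and $e_m=f_m=0$ where $h=0$. So on that category this is exactly the definition of [BKK].

**Why the operators must be extended.** The unmodified operators $q^{-1}te_m$ and $f_m$ have anticommutator $(1-q^{2h})/(1-q^2)$. They therefore preserve no lattice if a weight with $h<0$ occurs.

Now consider any rescaling of $e_m,f_m$ by functions of $h$ that admits a crystal base. Wherever an $m$-arrow occurs, the anticommutator must have residue $1$, as in (2). On $h=0$ we have $(\tilde e_m\tilde f_m)^2=0$, whereas an arrow leaving $b$ would give $\tilde e_m\tilde f_mb=b$. So for any such rescaling, including (1),
$$\tilde e_m=\tilde f_m=0\quad\text{on the weight spaces of }\bar L\text{ with }h=0.\tag{3}$$

### 2.3. Patterns and strands

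Let $0\le k\le n$. For a dominant weight $\nu\in\mathbb Z^{m+k}$ of $\mathfrak{gl}(m|k)$, put
$$x_i=\nu_i+m-i,\qquad y_j=j-1-\nu_{m+j},$$
$$X=\{x_1>\dots>x_m\},\qquad Y=\{y_1<\dots<y_k\}.$$
The *core* of $\nu$ is the function $1_X-1_Y$ on $\mathbb Z$. Points of $X\cap Y$ are marked $\times$, and points outside $X\cup Y$ are marked $\circ$. We write $|\nu|$ for the sum of the entries of $\nu$.

For a dominant weight $\nu'$ of $\mathfrak{gl}(m|k-1)$, write $\nu'\prec\nu$ if
$$x_i-x_i'\in\{0,1\}\quad(1\le i\le m),\qquad y_j\le y_j'<y_{j+1}\quad(1\le j<k).$$
A *pattern with top $\lambda$* is a chain $P=(\lambda^0\prec\lambda^1\prec\dots\prec\lambda^n=\lambda)$. Let $X^k,Y^k$ be the sets attached to $\lambda^k$.

Consider the planar graph with vertices $(k,p)$, where $0\le k\le n$ is the level and $p\in\mathbb Z$. Join $(k-1,p)$ to $(k,p)$ by a vertical edge and to $(k,p+1)$ by a diagonal edge. A pattern is the same as the following two families of paths from level $0$ to level $n$:

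- $m$ vertex-disjoint *red* paths, occupying $X^k$ at level $k$;
- vertex-disjoint *blue* paths, one from each vertex of level $0$, vertical far to the left and diagonal far to the right, occupying $\mathbb Z\setminus Y^k$ at level $k$.

This is clear for the red paths. For the blue paths, put $y'_0=-\infty$ and $y'_k=\infty$. In each interval $(y'_{j-1},y'_j)$, disjointness forces the steps to be first vertical and then diagonal. They leave exactly one point $y_j\in(y'_{j-1},y'_j]$ uncovered, and every choice of that point occurs.

Superpose the two families and erase the edges carrying both colours. Join the remaining edges as follows.

- At an interior vertex used by one path, join its lower edge to its upper edge.
- At a vertex used by two paths, join the two lower edges to each other and the two upper edges to each other, whenever they are present.

The resulting disjoint curves are the *strands*. They are finite, because there are only finitely many red edges.

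Orient blue edges upward and red edges downward. This orients each strand. A strand that is not a loop starts at level $0$ or at a $\times$ of level $n$, and it ends at a $\circ$ of level $n$.

**Definition.** A pattern is *admissible* if every strand starting at a $\times$ of level $n$ ends to the right of its starting point.

### 2.4. The graph $\Gamma(\lambda)$

For a hook partition $\kappa$, let $B(\kappa)$ be the tableau crystal of [BKK], with string functions $\varepsilon_i,\varphi_i$. Write $h(S)$ for $h(\operatorname{wt}S)$.

Given a dominant $\lambda$, choose an integer $N$ with $\lambda_m+N\ge n$ and $N-\lambda_{m+1}\ge m$. Let $\kappa$ be the partition with rows $\lambda_1+N,\dots,\lambda_m+N$. Let $\tau$ be the partition with columns $N-\lambda_{m+n},\dots,N-\lambda_{m+1}$.

On $B(\kappa)\times B(\tau)$, set $\operatorname{wt}(S,T)=\operatorname{wt}S-\operatorname{wt}T-N\delta$. Define $\tilde f_i(S,T)=(\tilde f_iS,T)$ when
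$$
\begin{cases}\varphi_i(S)>\varphi_i(T)&\text{for }i<m,\\ h(S)\ge h(T)&\text{for }i=m,\\ \varepsilon_i(S)\ge\varepsilon_i(T)&\text{for }i>m,\end{cases}\tag{4}
$$
and $\tilde f_i(S,T)=(S,\tilde e_iT)$ otherwise. A pair containing $0$ is read as $0$.

Let $S_0$ have row $i$ filled with the letter $i$. Let $T_0$ have each row of length $r$ filled with the $r$ largest letters. By [BKK, §4.2], these are the genuine highest and lowest weight tableaux of their shapes. So $(S_0,T_0)$ has weight $\lambda$, and every other pair has smaller weight.

Let $\Gamma(\lambda)$ be the connected component of $(S_0,T_0)$. It is independent of $N$ by Lemma 5.1.

A *$k$-component* is a connected component for the colours $i<m+k$. We will show that the $k$-component of a vertex $b\in\Gamma(\lambda)$ has a greatest weight. Let $\lambda^k(b)$ consist of the first $m+k$ entries of that weight, and put $P(b)=(\lambda^0(b),\dots,\lambda^n(b))$.

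### 2.5. The result

**Main Theorem.** *Let $\lambda$ be any dominant weight.*

1. *The map $b\mapsto P(b)$ induces a bijection from the $0$-components of $\Gamma(\lambda)$ to the patterns with top $\lambda$.*
2. *$V(\lambda)$ has a crystal base. Its crystal is obtained from $\Gamma(\lambda)$ by deleting the $m$-arrows with $h=0$ and keeping the vertices $b$ for which $P(b)$ is admissible.*
3. *With $s_\nu$ the Laurent Schur polynomial,*
$$\operatorname{ch}V(\lambda)=\sum_{\substack{P\text{ admissible}\\ \text{with top }\lambda}}s_{\lambda^0}(\xi_1,\dots,\xi_m)\prod_{k=1}^n\xi_{m+k}^{\,|\lambda^k|-|\lambda^{k-1}|}.$$
4. *Every module, semisimple or not, has a crystal base. For any two crystal bases of a module, there is a weight-preserving linear isomorphism $\bar L\cong\bar L'$ commuting with all Kashiwara operators.*

**Example.** Take $m=n=2$ and $\lambda=(1,0|0,-1)$. Here $X=Y=\{0,2\}$, so $\lambda$ is doubly atypical, and $V(\lambda)\notin\mathcal O_{\rm int}$. Write a red path as its positions at levels $0,1,2$. There are eight admissible patterns:

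| $Y^1$ | left red path | right red path |
|---|---|---|
| $\{0\}$ | $(0,0,0)$ | $(2,2,2)$ or $(1,2,2)$ |
| $\{1\}$ | $(0,0,0)$ or $(-1,0,0)$ | $(2,2,2)$, $(1,2,2)$ or $(1,1,2)$ |

Each contributes a $\mathfrak{gl}_2$-character whose dimension is the distance between the two starting points. The total is $(2+1)+(2+1+1)+(3+2+2)=14=\dim\mathfrak{psl}(2|2)$.

## 3. Known results used

Write $U_k=U_q(\mathfrak{gl}(m|k))$. It acts on $U$-modules through the generators $e_i,f_i$ with $i<m+k$ and $d_a$ with $a\le m+k$.

**(Q1) Kac modules** [Kw, §2]. Let $V_{\rm ev}(\nu)$ be the irreducible module of highest weight $\nu$ over the even subalgebra $U_{\rm ev}=U_q(\mathfrak{gl}(m|0)\oplus\mathfrak{gl}(0|k))$. The Kac module $K(\nu)$ is induced from it, with $e_m$ acting by zero. As a $U_k^-$-module it is $U_k^-\otimes_{U^-_{\rm ev}}V_{\rm ev}(\nu)$, and
$$\operatorname{ch}K(\nu)=\operatorname{ch}V_{\rm ev}(\nu)\prod_{i\le m,\ j\le k}(1+\xi_{m+j}/\xi_i).$$
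It is irreducible if $X\cap Y=\emptyset$.

**(Q2) Crystals.** The polynomial module $V_\kappa$ of hook shape $\kappa$ has a crystal base with connected crystal $B(\kappa)$ [BKK, Theorems 4.8 and 5.1]. For the even colours, $V_{\rm ev}(\nu)$ has a crystal base with connected crystal [Ka].

Tensor products of crystal bases are crystal bases for each even colour [BKK, Proposition 2.8]. The operator $\tilde f_i$ acts on the first factor of $b_1\otimes b_2$ if $\varphi_i(b_1)>\varepsilon_i(b_2)$ for $i<m$, and if $\varphi_i(b_2)\le\varepsilon_i(b_1)$ for $i>m$. Otherwise it acts on the second factor. This is a statement about $U_q(\mathfrak{sl}_2)$ only.

**(Q3) Decomposition numbers** ([Br], in the form given in [MS, §3]). The *cap diagram* of a dominant weight $\mu$ is the unique noncrossing matching of each $\times$ with a $\circ$ to its right such that no unmatched $\circ$ lies under a cap. The multiplicity $[K(\lambda):V(\mu)]$ is $1$ if $\lambda$ is obtained from $\mu$ by interchanging $\times$ and $\circ$ at the ends of some of these caps. Otherwise it is $0$.

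This is stated there for $\mathfrak{gl}(m|n)$. It holds for $U$ because the classical and quantum irreducible characters agree; see [Zh] and [Ge, Theorem 1.2]. The equality for $m=n$ also follows from that for $\mathfrak{gl}(m+1|n)$, by taking the weight spaces with maximal first coordinate.

**(Q4) Central elements** (Drinfeld's construction; see [ZG, LWY] for the super case). For each $r\ge1$, the algebra $U_k$ has a central element $c_{k,r}$ that acts on highest weight vectors as
$$\sum_{i=1}^m(q^{m-i}d_i)^{2r}-\sum_{j=1}^k(q^{j-1}d_{m+j}^{-1})^{2r}.$$
To recall the construction, the partial quantum supertrace of $\mathcal R_{21}\mathcal R$ over a module $W$ is central. Its eigenvalue at highest weight $\nu$ is $\sum_\mu\operatorname{sdim}(W_\mu)\,q^{2(\nu+\rho,\mu)}$. Each supersymmetric power sum is an integer combination of supercharacters of polynomial modules. The corresponding combination of these elements is $c_{k,r}$, up to a power of $q$.

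## 4. Lattices and tensor products

Put $\mathbb F=\mathbb Q(q,z)$. A *twisted module* is a finite-dimensional $U\otimes\mathbb F$-module graded by $\mathbb Z^{m+n}$, where $d_a$ acts on weight $\mu$ by $zq^{\mu_a}$ for $a\le m$ and by $q^{\mu_a}$ for $a>m$. Thus $t$ acts by $\zeta=zq^{h(\mu)}$. The twist does not affect the subalgebras $U_q(\mathfrak{sl}_2)$ of the even colours.

Fix an irrational number $\eta\in(0,1)$. Let $\operatorname{val}_\pm$ be the monomial valuations of $\mathbb F$ with $\operatorname{val}_\pm q=1$ and $\operatorname{val}_\pm z=\pm\eta$. Both have residue field $\mathbb Q$.

For either valuation, §2.2 defines crystal bases of twisted modules. One replaces $A$ by the valuation ring and reduces modulo its maximal ideal. The third case of (1) never occurs for a twisted module.

A finitely generated torsion-free module over a valuation ring is free. Hence a crystal lattice induces crystal lattices on submodules and quotients, and their reductions form an exact sequence.

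Let $\mathcal E$ be the free $\mathbb Q$-algebra on the Kashiwara operators and the projections onto weight spaces. It acts on $\bar L$. We will use the standard fact that, in characteristic zero, the traces of all words determine the composition factors of a finite-dimensional $\mathcal E$-module.

The next lemma holds for ordinary and twisted modules, and for any subset of the colours.

**Lemma 4.1.**

(a) *The composition factors of $\bar L$ do not depend on the crystal lattice $L$.*

(b) *If $(L,B)$ is a crystal base, then $\bar L$ is semisimple.*

(c) *The span of a connected component of the crystal is generated by any one of its vertices. It is simple if it has a weight of multiplicity one.*

*Proof.* (a) The trace of a word on $\bar L$ is the residue of its trace on the module.

(b) Declare $B^\bullet$ orthonormal. Then $\tilde e_i$ and $\tilde f_i$ are adjoint, and the weight projections are self-adjoint. The form is positive definite, so the orthogonal complement of a submodule is a complementary submodule.

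(c) Words act on the vertices as signed partial injections, and some word takes any given vertex of the component to any other. This proves the first claim. Now take a nonzero vector in the span. Move one vertex of its support to the weight of multiplicity one, and project onto that weight. The result is a nonzero multiple of a vertex, which generates the span. ∎

**Proposition 4.2.** *Let $M_1$ be an ordinary or twisted module with a crystal base. Assume that on each weight space either $\operatorname{val}\zeta>0$, or $\zeta=1$ and $e_m=f_m=0$. Let $M_2$ be any ordinary module with a crystal base. Then the tensor product of the crystal bases is a crystal base of $M_1\otimes M_2$.*

*Let $\zeta_1,\zeta_2$ be the eigenvalues of $t$ on the two factors, and put $\zeta=\zeta_1\zeta_2$. The odd operators act as zero if $\zeta=1$. They act on the first factor if $\operatorname{val}\zeta_1>0$ and $\operatorname{val}\zeta>0$. Otherwise they act, up to sign, on the second factor.*

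*Proof.* For an even colour, a crystal base splits into standard strings. Indeed, lift the top vertex of each string, apply $1-\tilde f_i\tilde e_i$, and use Nakayama's lemma. So (Q2) applies after extension of scalars.

For the odd colour, omit the subscript $m$. If $\zeta_1=1$, the operators are $\sigma\otimes\tilde e$ and $\sigma\otimes\tilde f$.

If $\operatorname{val}\zeta_1>0$ and $\operatorname{val}\zeta_2\ge0$, they are
$$\tilde e\otimes1+\zeta_1\,\sigma\otimes q^{-1}\zeta_2e,\qquad \tilde f\otimes1+\zeta_1\,\sigma\otimes f.$$
The operators $q^{-1}\zeta_2e$ and $f$ preserve the lattice of $M_2$ on these weight spaces; for $\zeta_2=1$ this follows from (3). So the second terms reduce to zero.

Finally, if $\operatorname{val}\zeta_1>0>\operatorname{val}\zeta_2$, then
$$\Delta e=q(\zeta^{-1}\tilde e\otimes1-\sigma\otimes\tilde e),\qquad \Delta f=\tilde f\otimes1+\zeta\,\sigma\otimes\tilde f .$$
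Substituting in (1) gives the stated rule in each of its three cases.

The operators preserve $\zeta_1$ and $\zeta_2$, so the axioms follow from those for the factors. ∎

The algebra $U$ has an automorphism
$$d_a\mapsto d_a^{-1},\qquad e_i\leftrightarrow f_i\ \ (i\ne m),\qquad e_m\mapsto-qf_m,\qquad f_m\mapsto q^{-1}e_m .$$
Let $M^\vee$ be the pullback of $M$ by this automorphism.

**Lemma 4.3.** *Suppose $h>0$ on all weights of an ordinary module $M$. Then a crystal base of $M$ is a crystal base of $M^\vee$, with weights negated and arrows reversed.*

*Proof.* The pullback interchanges $\tilde e_i$ and $\tilde f_i$. For $i=m$ this is immediate from (1). For $i\ne m$ it follows from $e_i^{(s)}f_i^{(l)}u=f_i^{(l-s)}u$ and the symmetry of $s(l-s)$. ∎

## 5. Generic Kac modules

Let $\kappa,\tau,N$ be as in §2.4.

**Lemma 5.1.** *Every element of $B(\kappa)$ or $B(\tau)$ has $h>0$. Replacing $N$ by $N+1$ does not change either coloured graph, and raises $h$ by one on both. In particular, $\Gamma(\lambda)$ is independent of $N$.*

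*Proof.* Row $m$ has at least $n$ entries, all at least $m$. Odd letters cannot repeat in a row, so this row contains $m$ or $m+1$. Thus $h>0$.

After $N$ is increased, row $m$ of $\kappa$ has more than $n$ boxes. The first column of every tableau is then $1,\dots,m$, and deleting it is a bijection onto the old set of tableaux.

Likewise, row $m+1$ of every tableau of the new shape $\tau$ is $m+1,\dots,m+n$. Deleting this row is also a bijection. Indeed, the entry of row $m$ in column $j$ is at most $m+j$, and all entries below it are at least $m+j$.

Use the column reading for $\kappa$ and the row reading for $\tau$ [BKK, Theorem 4.4]. The deleted letters form a consecutive tensor factor that is trivial for all even colours. This factor comes after some letter $m$ or $m+1$, and the odd operators act on the first such letter. So both bijections commute with all operators. They change the weights by $\omega$ and $(0^m|1^n)$, whose difference is $\delta$. ∎

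Let $K_z(\nu)$ be the twisted Kac module of $U_k$, with highest weight vector $u_\nu$. By (Q1) and the commutation relations, it has a weight basis in which:

- all $f_i$, and all $e_i$ with $i\neq m$, have matrices independent of $z$;
- $e_m$ has matrix $zC+z^{-1}C'$, with $C,C'$ defined over $\mathbb Q(q)$.

In particular, the even Kashiwara operators are independent of $z$. Specializing $z=q^s$ gives $K(\nu+s\omega)$. Substituting $q^sz$ for $z$ gives $K_z(\nu+s\omega)$.

**Lemma 5.2.** *$K_z(\nu)$ is irreducible. For $k\geq1$, its restriction to $U_{k-1}$ is $\bigoplus_{\nu'\prec\nu}K_z(\nu')$.*

*Proof.* Irreducibility means that the functionals taking $v$ to the coefficient of $u_\nu$ in $e_{i_1}\cdots e_{i_r}v$ span the dual space. By (Q1), this rank condition holds at $z=q^s$ for large $s$. Hence it holds over $\mathbb F$.

Every irreducible twisted module is a quotient of a twisted Kac module, so it is itself one. Put $\xi_{m+k}=1$ in the character formula. The Pieri rule and the branching rule for $\mathfrak{gl}_k$ show that the composition factors of the restriction are the $K_z(\nu')$ with $\nu'\prec\nu$, each occurring once. By (Q4) they have distinct central characters, so the sum is direct. ∎

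Iterating gives a decomposition
$$K_z(\lambda)=\bigoplus_PK_P\tag{5}$$
over the patterns with top $\lambda$. Each $K_P$ is an irreducible $U_0$-module. Its character is the term attached to $P$ in part 3 of the Main Theorem.

**Lemma 5.3.** *For either valuation and any crystal lattice $L$ of $K_z(\nu)$, the $\mathcal E$-module $\bar L$ is simple.*

*Proof.* Let $E$ be a composition factor of $\bar L$. For even $i$, suitable powers of $\tilde e_i$ and $\tilde f_i$ are inverse bijections between reflected weight spaces. So $\operatorname{ch}E$ is invariant under $S_m\times S_k$.

By (2), $\tilde e_m\tilde f_m+\tilde f_m\tilde e_m=1$ on $E$. Also $\tilde f_m^2=0$. Thus the kernel of $\tilde f_m$ equals its image, and $\xi_m+\xi_{m+1}$ divides $\operatorname{ch}E$. By symmetry,
$$\prod_{i\le m,\ j\le k}(\xi_i+\xi_{m+j})\quad\text{divides}\quad\operatorname{ch}E .$$
For $k=0$ this statement is vacuous.

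Grade by total degree in $\xi_{m+1},\dots,\xi_{m+k}$. The highest and lowest degrees of $\operatorname{ch}E$ differ by at least $mk$. Those of $K_z(\nu)$ differ by exactly $mk$. Hence $E$ is nonzero in the lowest degree of $K_z(\nu)$.

That graded piece of $K_z(\nu)$ is $V_{\rm ev}(\nu)\otimes\mathbb F$. Its reduction is simple for the even colours, by (Q2) and Lemma 4.1(a),(c). So $E$ contains the weight $\nu$. Since this weight has multiplicity one in $\bar L$, there is only one composition factor. ∎

**Lemma 5.4.** *For large $N$ and either valuation, $K_z(\kappa|0)$ has a crystal base with crystal $B(\kappa)$.*

*Proof.* Fix one allowed value of $N$, with its partition $\kappa$, and write $u$ for the highest weight vector. By (Q1), (Q2) and Lemma 5.1, the specialization at $z=q^s$ has a crystal base with graph $B(\kappa)$ for every $s\ge0$. Scale this base so that $u$ represents the highest vertex.

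For each vertex $b$, choose a word $w_b$ in the Kashiwara operators taking the highest vertex to $b$. Let $w_b^*$ be the reversed word with $\tilde e_i$ and $\tilde f_i$ interchanged. For $g\in\{1,\tilde e_i,\tilde f_i\}$, define a matrix $G_g(z)$ by
$$G_g(z)_{bc}=\text{the coefficient of }u\text{ in }w_b^*\,g\,w_c\,u .$$
Only the first case of (1) occurs, and $q^{-1}te_m$ is polynomial in $z$. So $G_g(z)$ is polynomial in $z$.

The matrix $G_g(q^s)$ has entries in $A$. Its residue is the matrix of $g$ in the signed crystal basis given by the vectors $w_cu$.

For large $s$, both $G_g(q^sz)-G_g(0)$ and $G_g(q^s)-G_g(0)$ have positive valuation. Hence $G_g(q^sz)$ is integral and has the same residue as $G_g(q^s)$. In particular, $G_1(q^sz)$ reduces to the identity.

The vectors $w_cu$ therefore form a weight basis of $K_z((\kappa|0)+s\omega)$. In this basis $g$ has matrix $G_1(q^sz)^{-1}G_g(q^sz)$. So these vectors span a crystal lattice and give the required crystal base. ∎

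**Proposition 5.5.** *For each valuation $\operatorname{val}_\pm$, the module $K_z(\lambda)$ has a crystal base $(L_\pm,B_\pm)$ with*
$$L_\pm=\bigoplus_P(L_\pm\cap K_P).$$
*The crystal of $(L_+,B_+)$ is $\Gamma(\lambda)$. The reduction of $L_+\cap K_P$ is spanned by a single $0$-component, consisting of the vertices $b$ with $P(b)=P$.*

*Proof.* Take $N$ large. Let $M$ be $K_z(\kappa|0)\otimes V_\tau^\vee$, with weights shifted by $-N\delta$. By Lemmas 4.3 and 5.4 and Proposition 4.2, it has a crystal base. For $\operatorname{val}_+$ its crystal is given by (4), since $\operatorname{val}_+(zq^h)>0$ exactly when $h\ge0$.

The weight space $M_\lambda$ generates a quotient of $K_z(\lambda)$, which is $K_z(\lambda)$ itself by Lemma 5.2. Let $L_\pm$ be the induced lattice on this submodule. Its reduction contains the vertex $(S_0,T_0)$ and is simple by Lemma 5.3. By Lemma 4.1(c), it is the span of the component of that vertex. This gives the crystal base.

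Now restrict to $U_{n-1}$, and put $L_\nu=L_\pm\cap K_z(\nu)$ for $\nu\prec\lambda$. The submodules $\bar L_\nu\subset\bar L_\pm$ are simple by Lemma 5.3, and they have distinct characters. Their sum is therefore direct, and it is all of $\bar L_\pm$ by dimension. Nakayama's lemma gives $L_\pm=\bigoplus L_\nu$.

The span of an $(n-1)$-component is a sum of some of the $\bar L_\nu$. A maximal $\nu$ among these is a weight of multiplicity one in that span. By Lemma 4.1(c) the span is simple, so it is a single $\bar L_\nu$.

Thus the crystal base splits into crystal bases of the $K_z(\nu)$, whose crystals are the $(n-1)$-components. Repeat this argument down to $U_0$. ∎

This proves part 1 of the Main Theorem.

## 6. Separating the composition factors

Let $\chi(P)$ be the sequence of cores of $\lambda^0,\dots,\lambda^n$. Fix a sequence $\chi$ that arises from some pattern.

At the vertex $(k,p)$, the total number of paths is $1+1_{X^k}(p)-1_{Y^k}(p)$, which is determined by $\chi$. All paths far to the left are vertical. Working from left to right, these numbers therefore determine the multiplicity of every edge. So the uncoloured strands depend only on $\chi$.

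Call a strand with both ends at level $n$ a *cap*, and let $\ell(\chi)$ be the number of loops.

**Lemma 6.1.** *There is a dominant weight $\mu(\chi)$ such that, for every dominant $\lambda$,*
$$\#\{P\text{ with top }\lambda:\ \chi(P)=\chi\}=2^{\ell(\chi)}\,[K(\lambda):V(\mu(\chi))].$$
*A pattern $P$ with top $\lambda$ is admissible if and only if $\mu(\chi(P))=\lambda$.*

*Proof.* Along a strand, the colour is preserved at singly occupied vertices and changes at doubly occupied vertices. So each strand has two possible colourings. Any independent choice of these gives two vertex-disjoint families of paths.

Every vertex of level $0$ must carry a blue path. This fixes the colouring of the strands with an end at level $0$, and imposes no other condition. So the patterns with core sequence $\chi$ correspond to the colourings of the finitely many loops and caps.

Recolouring a loop does not change the top. Recolouring a cap interchanges the $\times$ and $\circ$ at its ends.

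Let $\mu(\chi)$ be the top obtained when each cap has its $\times$ on the left. The caps do not cross. Every $\circ$ that is not on a cap is joined to level $0$, so it cannot lie between the ends of a cap. Hence the caps form the cap diagram of $\mu(\chi)$. The count follows from (Q3), and the last assertion is the definition of admissibility. ∎

Let $R\subset\mathbb F$ be the ring obtained from $\mathbb Q(q)[z^{\pm1}]$ by inverting $1-q^{2s}z^{2}$ and $1-q^{2s}z^{-2}$ for all $s\ge1$. Elements of $R$ can be evaluated at $z=1$.

Let $\pi_\chi$ be the projection of $K_z(\lambda)$ onto $\bigoplus_{\chi(P)=\chi}K_P$ in the decomposition (5).

For an ordinary module $M$, let $M[\chi]$ be the simultaneous generalized eigenspace of the commuting operators $c_{k,r}$ with eigenvalues
$$\sum_{x\in X^k}q^{2rx}-\sum_{y\in Y^k}q^{2ry}.$$
These eigenvalues depend only on $\chi$, and they determine it. The functor $M\mapsto M[\chi]$ is exact.

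**Lemma 6.2.** *The projection $\pi_\chi$ is a polynomial in the $c_{k,r}$ with coefficients in $R$. At $z=1$ it specializes to the projection of $K(\lambda)$ onto $K(\lambda)[\chi]$.*

*Proof.* Let $Z$ be the $R$-algebra of operators on $K_z(\lambda)$ generated by the $c_{k,r}$. It acts on $K_P$ through the homomorphism $\psi_P:Z\to R$ given by
$$\psi_P(c_{k,r})=\sum_{x\in X^k}(z^2q^{2x})^r-\sum_{y\in Y^k}(q^{2y})^r .$$

Suppose $\ker\psi_P$ and $\ker\psi_{P'}$ lie in a common maximal ideal. Then $\psi_P$ and $\psi_{P'}$ agree modulo a maximal ideal of $R$. Let $z_0$ be the image of $z$ in the residue field. By the Vandermonde determinant, the formal sum of field elements
$$\sum_{x\in X^k}[z_0^2q^{2x}]-\sum_{y\in Y^k}[q^{2y}]$$
is the same for $P$ and $P'$, for every $k$.

If $z_0^2=1$, this says that $\chi(P)=\chi(P')$. Otherwise $z_0^2\notin q^{2\mathbb Z}$, by the definition of $R$. Then no terms cancel, and $P=P'$.

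So the ideals $\bigcap_{\chi(P)=\chi}\ker\psi_P$ are pairwise comaximal. Their intersection is zero, and the Chinese remainder theorem gives $\pi_\chi\in Z$.

For the last assertion, set $z=1$ in the identities
$$\sum_\chi\pi_\chi=1,\qquad \pi_\chi\prod_{\chi(P)=\chi}\bigl(c_{k,r}-\psi_P(c_{k,r})\bigr)=0. \qquad ∎$$

**Proposition 6.3.** *If $\mu\ne\mu(\chi)$, then $V(\mu)[\chi]=0$.*

*Proof.* The sequence $\chi$ determines $\lambda^0$. Hence it determines the common dimension $D$ of the spaces $K_P$ with $\chi(P)=\chi$.

The rank of an idempotent is its trace, so it is unchanged by specialization. Lemmas 6.1 and 6.2 therefore give, for every $\lambda$,
$$\sum_\mu[K(\lambda):V(\mu)]\dim V(\mu)[\chi]=\dim K(\lambda)[\chi]=2^{\ell(\chi)}D\,[K(\lambda):V(\mu(\chi))].$$
The right side is nonzero for only finitely many $\lambda$. So the function
$$a(\mu)=\dim V(\mu)[\chi]-2^{\ell(\chi)}D\,\delta_{\mu,\mu(\chi)}$$
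has finite support. It satisfies $\sum_\mu[K(\lambda):V(\mu)]\,a(\mu)=0$ for all $\lambda$. If $a\ne0$, take $\lambda$ minimal in its support. Since the decomposition matrix is unitriangular, we get $a(\lambda)=0$, a contradiction. ∎

Now fix $\lambda$, and let $\pi$ be the projection of $K_z(\lambda)$ onto the sum of the $K_P$ with $P$ admissible. By Lemma 6.1,
$$\pi=\sum_{\mu(\chi)=\lambda}\pi_\chi .$$
So $\pi$ has matrix entries in $R$.

Let $J$ be the kernel of $K(\lambda)\to V(\lambda)$. No composition factor of $J$ is $V(\lambda)$. Proposition 6.3 therefore shows that
$$\pi|_{z=1}\ \text{ acts as }0\text{ on }J\text{ and as }1\text{ on }V(\lambda).\tag{6}$$

## 7. Specialization and proof of the Main Theorem

**Lemma 7.1 (maximum principle).** *Let $F\in R$ satisfy $\operatorname{val}_+F\ge0$ and $\operatorname{val}_-F\ge0$. Then $F|_{z=1}\in A$, and its residue equals the $\operatorname{val}_+$-residue of $F$.*

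*Proof.* Each denominator $1-q^{2s}z^{\pm2}$ has residue $1$ for both valuations, and also at $z=1$. So we may assume that $F=\sum_ra_rz^r$ is a Laurent polynomial.

The hypotheses say that $\operatorname{val}a_r\ge|r|\eta$. For $r\ne0$ this inequality is strict, because $\eta$ is irrational. Thus every $a_r$ lies in $A$, and both residues equal that of $a_0$. ∎

### Proof of part 2

**Step 1: a lattice with semisimple reduction.** Consider the ordinary module $V_\kappa\otimes V_\tau^\vee$, with weights shifted by $-N\delta$. It has a crystal base by (Q2), Lemma 4.3 and Proposition 4.2. Its greatest weight is $\lambda$, so $V(\lambda)$ is a subquotient.

Let $L$ be the induced crystal lattice of $V(\lambda)$. By Lemma 4.1(b), $\bar L$ is a subquotient of a semisimple $\mathcal E$-module, so it is semisimple. By (3), applied to the tensor product, the odd operators vanish on the weight spaces of $\bar L$ with $h=0$.

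**Step 2: operators independent of the valuation.** Call the following operators on $K_z(\lambda)$ the *restricted generators*:

- the weight projections;
- the even Kashiwara operators;
- the operators equal to $\tilde e_m$, respectively $\tilde f_m$, where $h\ne0$, and equal to zero where $h=0$.

For $h\neq0$, both numbers $\operatorname{val}_\pm(zq^h)$ have the sign of $h$. So the restricted generators are the same for the two valuations. They have matrices over $\mathbb Q(q)[z^{\pm1}]$, and they preserve both $L_+$ and $L_-$. At $z=1$ they preserve $J$, and they induce the $\mathcal E$-action of Step 1 on $\bar L$.

By Proposition 5.5, $\pi$ also preserves both lattices. Hence Lemma 7.1 applies to the trace of any product of restricted generators and copies of $\pi$.

On $\bar L_+$, the restricted generators act according to the graph $\Gamma(\lambda)$ with its $m$-arrows at $h=0$ deleted. The operator $\pi$ acts as the coordinate projection onto
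$$E=\operatorname{span}\{b\in\Gamma(\lambda):P(b)\text{ is admissible}\}.$$

**Step 3: $E$ is stable.** Let $g$ be a restricted generator. Let $g^*$ be the generator obtained by interchanging $\tilde e$ and $\tilde f$. Put
$$F=\operatorname{tr}\bigl(\pi g^*(1-\pi)g\bigr).$$
At $z=1$, (6) shows that $1-\pi$ maps into $J$. The operator $g^*$ preserves $J$, and $\pi$ kills it. So $F|_{z=1}=0$.

The $\operatorname{val}_+$-residue of $F$ counts the admissible vertices that $g$ sends to non-admissible vertices. By Lemma 7.1 there are none. So the restricted generators make $E$ an $\mathcal E$-module. It is semisimple by the proof of Lemma 4.1(b).

**Step 4: comparison of traces.** Let $w$ be a word in the restricted generators. By (6), the value of $\operatorname{tr}(\pi w)$ at $z=1$ is the trace of $w$ on $V(\lambda)$. Its $\operatorname{val}_+$-residue is the trace of $w$ on $E$. Lemma 7.1 gives
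$$\operatorname{tr}(w\mid\bar L)=\operatorname{tr}(w\mid E).$$

Both $\mathcal E$-modules are semisimple, so they are isomorphic. Let $B\subset\bar L$ be the image of $B_+\cap E$ under an isomorphism. The isomorphism preserves weights and commutes with the Kashiwara operators. Hence $(L,B)$ is a crystal base of $V(\lambda)$ with the stated crystal. ∎

### Proof of part 3

By part 2 and Proposition 5.5, $\operatorname{ch}V(\lambda)$ is the sum of $\operatorname{ch}K_P$ over the admissible patterns $P$. ∎

### Proof of part 4

Let $M$ be a module with composition series $M_1\subset\dots\subset M_r=M$. Choose weight-graded subspaces $W_j$ with $M_j=W_1\oplus\dots\oplus W_j$. By part 2, each $W_j\cong M_j/M_{j-1}$ has a crystal base $(L_j,B_j)$.

The Kashiwara operators preserve submodules, so they are block triangular. For a large integer $s$, put $L=\bigoplus_jq^{js}L_j$. Every off-diagonal block then maps $L$ into $qL$. So $L$ is a crystal lattice, and the rescaled sets $B_j$ together form a crystal base.

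The uniqueness assertion follows from Lemma 4.1(a),(b). ∎

## 8. Remarks on scope

**Recovery of the polynomial case.** For $V(\lambda)\in\mathcal O_{\rm int}$, the crystal base is unique up to a scalar [BKK, Lemma 2.7]. So our crystal is the tableau crystal of [BKK] in that case. Proposition 4.2 extends their tensor product rule by allowing the second factor to be arbitrary. Outside $\mathcal O_{\rm int}$ our odd operators differ from those of [Kw], and I do not claim that the graphs agree there.

**Connectedness cannot hold in general.** For $m\ne n$, the module $V(1,0,\dots,0|0,\dots,0,-1)$ has the character of $\mathfrak{sl}(m|n)$, so it contains a trivial $U_{\rm ev}$-submodule. Any crystal base then has a vertex of weight zero with no even arrows. By (3), that vertex is isolated. This holds for every rescaling of the odd generators.

**Polarizability cannot hold in general.** Where $h<0$, the anti-automorphism defining the polarization in [BKK] sends $\tilde f_m$ to $-\tilde e_m$. The two ends of an $m$-arrow would then have norms of opposite signs.

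**Uniqueness.** Part 4 determines $\bar L$ as a module over the Kashiwara operators. When the crystal is disconnected, I have not proved that every crystal base has a graph isomorphic to the one constructed here.
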